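\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3.5cm,vmargin=3.5cm]{geometry}
\usepackage{parskip}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bz}{\mathbf{0}}
\newcommand{\Tm}{T_{\min}}

\begin{document}

\title{Reeb pseudo-rotations of lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a non-degenerate Reeb flow on a star-shaped hypersurface in $\C^n$, invariant under multiplication by $i$, has either exactly $n$ or infinitely many simple closed orbits. No convexity or index condition is imposed. This settles the non-degenerate ``$n$ or infinity'' conjecture, the contact counterpart of the Hofer--Zehnder conjecture, for the standard lens spaces of order divisible by four, in every dimension. Under central symmetry alone, we show that more than $n$ symmetric orbits force infinitely many orbits. The proof plays a Smith inequality against a uniform bound on equivariant torsion, and then counts the orbits by averaging their indices.
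\end{abstract}

\maketitle

\section{Setup}\label{sec: setup}

We equip $\C^n$ with the symplectic form $\om(u,v)=\langle iu,v\rangle$. Throughout, $\Sigma\subset\C^n$ is a smooth closed hypersurface that meets each ray from the origin once, transversely, and satisfies $\Sigma=-\Sigma$. Let $H$ be the function, homogeneous of degree two, with $\Sigma=\{H=1\}$. The flow $\phi_t$ of $i\nabla H$ commutes with real dilations, and restricts to $\Sigma$ as the Reeb flow of $\frac12\om(z,dz)$. It is {\em non-degenerate} if no linearized return map of a closed orbit has a root of unity as an eigenvalue. A closed orbit is {\em symmetric} if it is preserved by $-1$, and {\em $i$-invariant} if it is preserved by multiplication by $i$.

As in \cite{CGG-filt}, we call the flow a {\em Reeb pseudo-rotation} if it has finitely many simple closed orbits $\gamma$. We write $T_\gamma$ for the period of $\gamma$, $\Delta_\gamma$ for its mean index, and $\Tm$ for the least period.

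\begin{rmk}\label{rmk: pseudorot}
In the Hamiltonian setting of \cite{S-PRQSR}, a pseudo-rotation is also required to be homologically minimal, and the question is raised there whether minimality follows from finiteness. This is a form of the Hofer--Zehnder conjecture; see \cite{S-HZ}. For Reeb flows on the standard sphere it becomes the ``$n$ or infinity'' conjecture: a pseudo-rotation should have exactly $n$ simple closed orbits, as an irrational ellipsoid does.
\end{rmk}

For the rest of this section the flow is a non-degenerate pseudo-rotation. We use generating functions as in \cite{Givental,Theret,Allais}. For $|t|\le\delta$, with $\delta$ small, the map $z\mapsto w=(z+\phi_tz)/2$ is a homeomorphism of $\C^n$, and
\[df_t(w)=\om(\,\cdot\,,\phi_tz-z)\]
defines a $C^1$ function $f_t$, homogeneous of degree two and smooth away from $0$. It has all the unitary symmetries of $H$, and satisfies $f_0=0$, $f_{-t}=-f_t$, and $\partial_tf_t(w)=H(z)$.

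A {\em tuple} is a vector $\ba=(a_1,\dots,a_N)\in[-\delta,\delta]^N$, and its {\em time} is $\sum a_k$. For $w\in(\C^n)^N$ set
\[F_\ba(w)=\sum_kf_{a_k}(w_k)+2\sum_{k<l}(-1)^{k+l}\om(w_k,w_l),\qquad s(w)=\sum_k(-1)^{k+1}w_k.\]
We consider three {\em sectors} $\theta\in\{0,\frac12,\frac14\}$, the last one only if $i\Sigma=\Sigma$:
\[F^0_\ba=F_\ba\ \ (N\text{ odd}),\qquad F^{1/2}_\ba=F_\ba\ \ (N\text{ even}),\qquad F^{1/4}_\ba=F_\ba-|s|^2\ \ (N\text{ odd}).\]
Differentiation shows that $w$ is a critical point of $F^\theta_\ba$ exactly when $w_k=(z_k+z_{k+1})/2$ for a sequence with $z_{k+1}=\phi_{a_k}z_k$ and $z_{N+1}=e^{2\pi i\theta}z_1$. Thus, if $\ba$ has time $t$, the critical points correspond to the solutions of
\begin{equation}\label{eq: twisted}\phi_tz=e^{2\pi i\theta}z.\end{equation}
We call $t$ {\em $\theta$-regular} if $z=0$ is the only solution. Otherwise, for $t>0$, the solutions form finitely many circles in $\Sigma/\pm1$, which we call the {\em $\theta$-orbits of period $t$}. The $0$-orbits are the closed orbits on $\Sigma$ up to sign. The $\frac12$-orbits are given by the symmetric $\gamma$, with $t\in T_\gamma(\frac12+\Z_{\ge0})$. The $\frac14$-orbits are given by the $i$-invariant $\gamma$, with $t\in T_\gamma(\kappa_\gamma/4+\Z_{\ge0})$, where $\kappa_\gamma\in\{1,3\}$.

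If $\ba$ has length $N$ and $\bb$ has odd length, then, writing $s=s(w)$ and $s'=s(w')$,
\begin{equation}\label{eq: concat}
F_{(\ba,0,\bb)}(w,v,w')=F_\ba(w)+F_\bb(w')+2\om\big(v+(-1)^Ns,\,v-s'\big).
\end{equation}

All homology is taken over $\F_2$. Let $F$ be an even $C^1$ function, homogeneous of degree two, on a real vector space $E$. We call $F$ {\em regular} if $0$ is its only critical point, and we only consider $F$ that are regular or quadratic. Put $K_F=\{F\ge0\}$, and let $A_F\subset\bP(E)$ be its projectivization. Define
\[M(F)=H^*\big(\Z/2;\,C_*(K_F,K_F\setminus0)\big),\]
the hypercohomology for the action of $\pm1$ on singular chains. It is a module over $H^*(B\Z/2)=\F_2[x]$. We grade it homologically, so that $x$ has degree $-1$, and subtract $\frac12\dim E$ from all degrees. Since $K_F$ is a cone and the action on $K_F\setminus0$ is free, there is an exact sequence
\begin{equation}\label{eq: ses}0\to\F_2[x]\cdot o\to M(F)\to H_*(A_F)\to0,\end{equation}
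where $o$ is the class of the origin and the last map shifts degrees. So $M(F)$ is the sum of a torsion module and a free module of rank one. Let $e(F)$ be the dimension of the torsion, and $\nu(F)$ the degree of a generator $\xi$ of the free part. Then
\begin{equation}\label{eq: betti}\dim H_*(A_F)=\nu(F)+\tfrac12\dim E+e(F).\end{equation}
For a quadratic form, $e=0$, and $\nu+\frac12\dim E$ is the dimension of a maximal non-negative subspace. If $F\le F'$, inclusion gives a {\em continuation map} $M(F)\to M(F')$. It preserves $o$, so its kernel is torsion and $\nu(F)\le\nu(F')$.

We use the following standard properties; see \cite{Givental,Theret,GKPS} for the first three.

\begin{enumerate}[label=(\roman*)]
\item\label{inv} {\em invariance:} a $C^1$-continuous path of regular functions induces an isomorphism of their modules, which commutes with maps defined along the whole path.

\item\label{stab} {\em stabilization:} if $F$ is regular, $Q$ is a non-degenerate quadratic form of signature zero, and $L$ is a maximal isotropic subspace for $Q$, then the inclusion $K_F\times L\subset K_{F\oplus Q}$ induces an isomorphism $M(F)\to M(F\oplus Q)$.
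\end{enumerate}

By \eqref{eq: concat}, appending two zeros to $\ba$ stabilizes $F^\theta_\ba$, up to a linear change of variables. The tuples of given length and time form a convex set. Hence, for $\theta$-regular $t$, the module $M(F^\theta_\ba)$ depends up to isomorphism only on $t$. We denote it by $M^\theta(t)$, and its invariants, which are locally constant in $t$, by $\nu^\theta(t)$ and $e^\theta(t)$. Using tuples of length one or two, we find
\begin{equation}\label{eq: initial}\nu^0(t)=n\ \ (0<t<\Tm),\qquad\nu^{1/2}(0)=0,\qquad\nu^{1/4}(0)=-n,\end{equation}
with no torsion in each case.

\begin{enumerate}[label=(\roman*),start=3]
\item\label{cross} {\em crossing:} let the entries of $\ba$ be non-decreasing along a path whose time passes, at positive speed, through a single non-regular value $t>0$. By Morse--Bott theory there is an exact triangle
\[M^\theta(t^-)\to M^\theta(t^+)\to\textstyle\bigoplus_C H_*(C)\xrightarrow{\,-1\,}M^\theta(t^-),\]
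where $C$ runs over the $\theta$-orbits of period $t$. The summand $H_*(C)$ lies in degrees $\mu,\mu+1$, where the {\em index} $\mu$ is half the signature of the Hessian of $F^\theta_\ba$ along $C$. On it, $x$ acts by the cap product with the class of the double cover $\Sigma\to\Sigma/\pm1$.

\item\label{index} {\em iteration formula:} for each $\gamma$ there are finitely many numbers $\alpha_{\gamma,j}$, with $T_\gamma\alpha_{\gamma,j}$ irrational, such that a $\theta$-orbit of period $t$ supported on $\gamma$ has index
\[\mu=\frac{\Delta_\gamma}{T_\gamma}\,t+c_\theta+\sum_j\big(1-2\{t\alpha_{\gamma,j}\}\big),\qquad c_0=c_{1/2}=0,\quad c_{1/4}=-\frac n2.\]
For $\theta=0$ this is the Conley--Zehnder index of the closed Reeb orbit.
\end{enumerate}

To see \ref{index}, note that the Hessian is the form $F^\theta$ built from the linearized flow. Switch on the linearized steps one after another. The kernel of the form is then the fixed space of $e^{-2\pi i\theta}D\phi_\tau(z)$, and its derivative on the kernel is the crossing form of \cite{RS}. So $\mu$ is the Robbin--Salamon index of this path preceded by the rotation from $1$ to $e^{-2\pi i\theta}$, with $n$ added if $\theta=\frac12$. Let $\tau_\gamma>0$ be least with $\phi_{\tau_\gamma}z=gz$ for some $g$ in the symmetry group, $\{\pm1\}$ or $\langle i\rangle$. The path ends at a power of $P=g^{-1}D\phi_{\tau_\gamma}(z)$, and its mean index is $t\Delta_\gamma/T_\gamma-2n\theta$. The map $P$ is the identity on the plane spanned by $z$ and $i\nabla H$, and has no roots of unity as eigenvalues on its symplectic complement. Now \ref{index} is the usual iteration formula \cite{Long}, with $e^{2\pi i\tau_\gamma\alpha_{\gamma,j}}$ the Krein-positive eigenvalues of $P$ on that complement.

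Finally, we record a consequence of \ref{cross}. If $e^\theta$ vanishes on both sides of $t$, the triangle is a short exact sequence, and so the $\theta$-orbits of period $t$ have the indices
\begin{equation}\label{eq: lacunary}\nu^\theta(t^-)+1,\quad\nu^\theta(t^-)+3,\quad\dots,\quad\nu^\theta(t^+)-1,\end{equation}
each occurring once. Whenever we list orbits, we order them by period, and by index when the periods agree.

\section{Results}\label{sec: results}

Our main theorem is the following dichotomy.

\begin{thm}\label{thm: main}
Let $\Sigma\subset\C^n$ be a star-shaped hypersurface with $i\Sigma=\Sigma$, whose Reeb flow is non-degenerate. Then the flow has either exactly $n$ or infinitely many simple closed orbits.

In the first case all of them are $i$-invariant, and the list of all closed orbits, iterates included, has Conley--Zehnder indices $n+1,n+3,n+5,\dots$. In particular, the flow is dynamically convex.
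\end{thm}

\begin{cor}\label{cor: lens}
Let $\Gamma\subset U(n)$ be a finite group that acts freely on $S^{2n-1}$ and contains the scalar $i$. Every non-degenerate contact form for the standard co-oriented contact structure on $S^{2n-1}/\Gamma$ has either exactly $n$ or infinitely many simple closed Reeb orbits. The first case occurs only if $\Gamma$ is cyclic.
\end{cor}

This applies to the lens spaces $S^{2n-1}/\langle e^{2\pi i/m}\rangle$ with $m$ divisible by $4$. Half of the argument needs only the antipodal symmetry, and proves the Hofer--Zehnder conjecture for non-contractible orbits on $\R P^{2n-1}$.

\begin{thm}\label{thm: sym}
Let $\Sigma=-\Sigma$ carry a non-degenerate Reeb pseudo-rotation. Then at most $n$ of its simple closed orbits are symmetric. If $n$ of them are, there are no others, and the list of all closed orbits has Conley--Zehnder indices $n+1,n+3,n+5,\dots$.
\end{thm}

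\begin{rmk}
For $n=2$ the dichotomy holds without any symmetry \cite{HWZ,CGHP,CGHHL}. In higher dimensions, the existence of $n$ orbits was proved for non-degenerate convex hypersurfaces in \cite{LZ}, for symmetric convex ones in \cite{LLZ}, and under weaker index conditions, in the non-degenerate case, in \cite{GK,DLLW}. Without such conditions, two orbits were found in \cite{AGKM}.

The closest earlier work is that of \c{C}ineli, Ginzburg and G\"urel \cite{CGG-convex}. They find $n$ orbits for every dynamically convex flow, and prove the dichotomy when the flow is moreover non-degenerate and centrally symmetric. See \cite{CGG-nosym} for their later work on removing the symmetry, and \cite{CGG-filt} for restrictions on pseudo-rotations that are not assumed dynamically convex. To my knowledge, for $n\ge3$ both the lower and the upper bound in Theorem \ref{thm: main} were previously known only under assumptions on the indices. Here dynamical convexity is a conclusion.
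\end{rmk}

\begin{rmk}
The strategy of opposing a Smith inequality to a bound that comes from products is due to Shelukhin \cite{S-HZ}, and Proposition \ref{prop: torsion} is modelled on \cite{KS}. Allais \cite{Allais} carried out this strategy on $\C P^n$ with generating functions, and the product and the first involution below are adapted from his work. Smith theory was applied to symmetric Reeb flows in \cite{CGG-convex}. Our use of return times goes back to \cite{LZ}, and Proposition \ref{prop: count} is a second-order relative of the resonance relation of \cite{Viterbo}.
\end{rmk}

\begin{rmk}
We do not settle the conjecture on the sphere without symmetry, nor do we treat degenerate flows. The symmetry $i$ is used only in Proposition \ref{prop: count}, which produces $n$ symmetric orbits. For $\theta=\frac12$ the same computation gives no information, so the dichotomy on $\R P^{2n-1}$ is reduced to that existence statement but is not proved.
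\end{rmk}

\section{Proof}

Throughout, the flow is a non-degenerate pseudo-rotation. We show that $e^0$ is bounded, and that it grows under doubling of $t$ whenever $e^{1/2}$ is non-zero. This forces $e^{1/2}$ and $e^{1/4}$ to vanish. The sector $\frac14$ then yields $n$ symmetric orbits, and these in turn force $e^0$ to vanish.

We begin with a comparison to rotations. There are $0<c_1<c_2$ with $c_1t|w|^2\le f_t(w)\le c_2t|w|^2$ for $t\in[0,\delta]$. Let $Q_c$ be the quadratic form obtained from $F^\theta_\ba$ by replacing every $f_{a_k}$ with $c|w|^2$. It generates the rotation by the angle $2N\arctan c$, and $\nu(Q_c)$ increases by $2n$ each time this angle passes a point of $2\pi(\theta+\Z)$. For $\ba=(t/N,\dots,t/N)$ we have
\begin{equation}\label{eq: sandwich}Q_{c_1t/N}\le F^\theta_\ba\le Q_{c_2t/N}.\end{equation}
Consequently $\nu^\theta(t)\to\infty$ as $t\to\infty$. Moreover, for $t'\ge c_2t/c_1$ the continuation map $M^\theta(t)\to M^\theta(t')$ factors through a free module, and so kills all torsion.

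\subsection{Smith inequalities}

\begin{lma}\label{lma: smith}
Let $F$ be regular. Then $\nu(-F)=-\nu(F)$ and $e(-F)=e(F)$. If $F$ is invariant under a linear involution, and $F_\pm$ are its restrictions to the eigenspaces $E_\pm$, then
\[|\nu(F)-\nu(F_+)-\nu(F_-)|\le e(F)-e(F_+)-e(F_-).\]
\end{lma}

\begin{proof}
Put $D=\dim E$ and $I(F)=\nu(F)+D/2$. The inclusion $K_F\subset E$ maps \eqref{eq: ses} to the same sequence for the zero function, whose module is free. Hence $H_*(A_F)\to H_*(\bP(E))$ has rank $I(F)$, and its kernel has dimension $e(F)$. The sets $A_F$ and $A_{-F}$ are manifolds that cover $\bP(E)$ and meet along their common boundary. Lefschetz duality therefore identifies $H_*(\bP(E))\to H_*(\bP(E),A_F)$ with the restriction $H^*(\bP(E))\to H^*(A_{-F})$. Comparing ranks gives $I(-F)=D-I(F)$, and comparing the dimensions of the targets gives $e(-F)=e(F)$.

The induced involution of $\bP(E)$ has fixed set $\bP(E_+)\sqcup\bP(E_-)$. The functions $F_\pm$ are regular, since their critical points are critical for $F$. The Smith inequality \cite[Chapter III]{Bredon} says that the total Betti number of the fixed set is at most that of the space. Applying it to $A_F$ and to $A_{-F}$, and using \eqref{eq: betti}, we get
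\[\pm\nu(F)+e(F)\ge\pm\big(\nu(F_+)+\nu(F_-)\big)+e(F_+)+e(F_-)\]
for both choices of sign.
\end{proof}

Reversing the order of a tuple and the signs of its entries turns $F_\ba$ into $-F_\ba$, with the variables reversed. Hence
\begin{equation}\label{eq: dual}\nu^0(-t)=-\nu^0(t).\end{equation}

Let $\ba$ have odd length and time $t$. By \eqref{eq: concat}, $F_{(\ba,0,\ba)}$ is invariant under the involution $(w,v,w')\mapsto(w',s+s'-v,w)$. On the eigenspace $\{w'=w,\ v=s\}$ it equals $2F_\ba(w)$. On the eigenspace $\{w'=-w\}$ it equals $2F_\ba(w)+4\om(v,s)=2F_{(\ba,0)}(w,v)$. So, whenever $2t$ is $0$-regular,
\begin{equation}\label{eq: smith0}
|\nu^0(2t)-\nu^0(t)-\nu^{1/2}(t)|\le e^0(2t)-e^0(t)-e^{1/2}(t).
\end{equation}

If $i\Sigma=\Sigma$, then $F_{(\ba,\ba)}(w,w')=F_\ba(w)+F_\ba(w')-2\om(s,s')$ is invariant under the involution $(w,w')\mapsto(-iw',iw)$. On the eigenspace $\{w'=iw\}$ it equals $2F^{1/4}_\ba(w)$. So, whenever $2t$ is $\frac12$-regular,
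\begin{equation}\label{eq: smith1}e^{1/2}(2t)\ge e^{1/4}(t).\end{equation}

\subsection{A uniform bound on torsion}

In this subsection all tuples have odd length, and we write $M(\ba)$ for $M(F_\ba)$. By \eqref{eq: concat}, for $\lambda\in[0,1]$ the linear embedding
\[(w,w')\mapsto\big(w,\ (1-\lambda)s+\lambda s',\ w'\big)\]
pulls $F_{(\ba,0,\bb)}$ back to $F_\ba\oplus F_\bb$. Together with the cross product of chains, it defines an $\F_2[x]$-bilinear product
\[M(\ba)\otimes M(\bb)\to M(\ba,0,\bb),\]
which is independent of $\lambda$. The product lowers the total degree by $n$, and commutes with continuation maps and with the isomorphisms of \ref{inv}. Since $o\cdot o=o$, a product of non-torsion elements is non-torsion.

The product is associative. Indeed, $s(w,v,w')=s-v+s'$. For either bracketing of three factors, use $\lambda=0$ in the left product and $\lambda=1$ in the right one. Both composites are then the map $(w,w',w'')\mapsto(w,s,w',s'',w'')$.

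For a zero tuple $\bz$, the function $F_\bz$ is a quadratic form of signature zero with a kernel of dimension $2n$. So $M(\bz)$ is free on a generator of degree $n$. For a tuple $\bb$ with non-negative entries, let $1_\bb\in M(\bb)$ be the image of this generator under continuation from the zero tuple of the same length.

Suppose that $F_\ba$ is regular. Multiplication by $1_{(0)}$ is induced by $(w,w')\mapsto(w,w',w')$. By \eqref{eq: concat} this is the map of \ref{stab}, with $L=\{v=w'\}$, so it is an isomorphism. Each $1_\bz$ is a power of $1_{(0)}$, since that power is non-torsion of degree $n$. Therefore multiplication by $1_\bb$ is the composite
\begin{equation}\label{eq: unit}M(\ba)\xrightarrow{\ \cong\ }M(\ba,0,\bz)\longrightarrow M(\ba,0,\bb),\end{equation}
whose second arrow is the continuation map.

\begin{prop}\label{prop: torsion}
Let $t,t'$ be $0$-regular, with $\eps=t+t'\in(0,\Tm)$, and suppose that all points of $[t,t+\eps]$ are $0$-regular. Then $c=2n-\nu^0(t)-\nu^0(t')$ is non-negative, and $x^c$ annihilates the torsion of $M^0(t)$.
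\end{prop}

\begin{proof}
Let $\ba,\bb$ have times $t,t'$, and put $\bc=(\bb,0,\ba)$. By \eqref{eq: initial}, $M(\bc)$ is free on a generator $\xi_\bc$ of degree $n$. Multiplication by $\xi_\bc$ is an isomorphism $M(\ba)\to M(\ba,0,\bc)$. To see this, deform $\bc$, keeping its time fixed, to a tuple with equal entries. Then $\xi_\bc=1_\bc$, and the second arrow in \eqref{eq: unit} crosses only regular values.

The product $\xi_\bb\xi_\ba$ is a non-zero element of $M(\bc)$ of degree $n-c$. Thus $c\ge0$ and $\xi_\bb\xi_\ba=x^c\xi_\bc$. If $y\in M(\ba)$ is torsion, then $y\xi_\bb$ is a torsion element of $M(\ba,0,\bb)\cong M^0(\eps)$, and so it vanishes. Hence
\[(x^cy)\,\xi_\bc=y(\xi_\bb\xi_\ba)=(y\xi_\bb)\xi_\ba=0,\]
and $x^cy=0$.
\end{proof}

\begin{prop}\label{prop: bounded}
The function $e^0$ is bounded on $(0,\infty)$.
\end{prop}

\begin{proof}
Let $t>0$ be $0$-regular, and let $\ba$ have time $t$. Apply Proposition \ref{prop: torsion} with $t'=-t+\eps$ and $\eps$ small. By \eqref{eq: dual} we have $c=2n$, so $x^{2n}$ annihilates the torsion of $M(\ba)$.

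By \eqref{eq: sandwich} there is a constant $C_0$ with the following property. For $C\ge C_0$ and $\bb=(C/N,\dots,C/N)$, the continuation $M(\bz)\to M(\bb)$ factors through the module of a quadratic form with $\nu\ge3n$. Then $1_\bb$ is divisible by $x^{2n}$, so multiplication by $1_\bb$ kills the torsion of $M(\ba)$. Choose $C\in[C_0,C_0+1]$ such that $C$ and $t+C$ are $0$-regular. By \eqref{eq: unit} and \ref{cross}, $e^0(t)$ is at most twice the number of $0$-orbits with period in $(t,t+C)$. As there are finitely many simple orbits, this number is bounded independently of $t$.
\end{proof}

\subsection{Symmetric orbits}

Call $d>0$ a {\em $\rho$-return time} if for every $\gamma$ there is an integer $k_\gamma$ with $|k_\gamma T_\gamma-d|<\rho$, and every $d\alpha_{\gamma,j}$ is within $\rho$ of an integer. By recurrence of linear flows on tori, for each $\rho>0$ every sufficiently long interval in $(0,\infty)$ contains a $\rho$-return time.

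\begin{prop}\label{prop: half}
For all $\frac12$-regular $t\ge0$ we have $e^{1/2}(t)=0$ and
\[\nu^{1/2}(t)=2\sum_{\gamma\ \mathrm{symmetric}}\Big\lfloor\frac t{T_\gamma}+\frac12\Big\rfloor.\]
\end{prop}

\begin{proof}
{\em Step 1: long windows without torsion.} By \eqref{eq: smith0} and Proposition \ref{prop: bounded}, the sum $\sum_{r\ge0}e^{1/2}(2^rt)$ is bounded uniformly for almost every $t\in[1,2]$. Hence
\begin{equation}\label{eq: log}\int_1^\infty e^{1/2}(t)\,\frac{dt}t<\infty.\end{equation}
Fix a $\frac12$-regular number $\ell>\max T_\gamma$, take $\rho$ small, and let $d$ be a large $\rho$-return time. The shift
\begin{equation}\label{eq: shift}(\gamma,t)\mapsto(\gamma,\,t+k_\gamma T_\gamma)\end{equation}
is a bijection from the $\frac12$-orbits with period in $[0,\ell]$ to those with period in $[d,d+\ell]$. It preserves strict inequalities between periods, and also equalities. Indeed, if two periods agree, then $T_\gamma/T_{\gamma'}$ is rational, so $k_\gamma T_\gamma-k_{\gamma'}T_{\gamma'}$ is a small element of a fixed discrete subgroup of $\R$, and therefore vanishes.

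Thus the non-regular values cut $[d,d+\ell]$ into intervals of length at least some $\eta>0$ independent of $d$. If $e^{1/2}$ is non-zero on one of them, the window contributes at least $\eta/(d+\ell)$ to \eqref{eq: log}. Since the return times have bounded gaps, there are arbitrarily large $d$ such that $e^{1/2}$ vanishes at all regular points of $[d,d+\ell]$. By \eqref{eq: lacunary}, the indices of the $\frac12$-orbits in such a window form an arithmetic progression with difference $2$.

{\em Step 2: return to small periods.} Every symmetric $\gamma$ occurs in each such window, and the indices there differ by a bounded amount. Letting $d\to\infty$ in \ref{index}, we see that the ratio $\Delta_\gamma/T_\gamma$ has the same value $R$ for all symmetric $\gamma$. The numbers $t\alpha_{\gamma,j}$ that occur for periods $t\le\ell$ are irrational, and there are finitely many of them. So, for $\rho$ small, \ref{index} shows that \eqref{eq: shift} changes each index by an integer within $\frac14$ of $Rd$. This integer is the same for all the orbits. As $\ell$ is arbitrary, the indices of {\em all} $\frac12$-orbits form an arithmetic progression with difference $2$.

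{\em Step 3: no torsion.} Suppose that torsion first appears on crossing $t_0>0$. Since $M^{1/2}(t_0^-)$ is free, \ref{cross} gives a short exact sequence
\[0\to M^{1/2}(t_0^-)\to M^{1/2}(t_0^+)\to V\to0,\qquad V=\textstyle\bigoplus_CH_*(C),\]
and the torsion of $M^{1/2}(t_0^+)$ injects into $V$. Let $q$ be the top degree of $V$. By Step 2, all later $\frac12$-orbits have index at least $q+1$, so all later continuation maps are injective in degrees below $q$. But all torsion is eventually killed, by \eqref{eq: sandwich}. Hence the torsion is concentrated in degree $q$, and is annihilated by $x$. On the other hand, each $C$ comes from a symmetric orbit, so its double cover is connected, and $x$ is injective on the degree $q$ part of $V$. This is a contradiction.

So $e^{1/2}=0$, and the formula for $\nu^{1/2}$ follows from \eqref{eq: initial} and \eqref{eq: lacunary}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: sym}]
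Let $m$ be the number of symmetric simple orbits. For $0$-regular $t>0$ put
\[u(t)=\nu^0(t)-2\sum_{\gamma\ \mathrm{symmetric}}\lfloor t/T_\gamma\rfloor.\]
By Proposition \ref{prop: half} and the identity $\lfloor2y\rfloor=\lfloor y\rfloor+\lfloor y+\frac12\rfloor$, inequality \eqref{eq: smith0} becomes
\begin{equation}\label{eq: u}|u(2t)-u(t)|\le e^0(2t)-e^0(t).\end{equation}
Since $e^0$ is bounded, for almost every $\tau>0$ the integers $u_r(\tau)=u(2^r\tau)$ are eventually constant in $r$. So $u_r$ converges in measure on every compact interval $J\subset(0,\infty)$.

Fix $\eps<\Tm/4$, and a compact interval $J\subset(0,\infty)$ of positive length. As translation is continuous in measure, the set
\[\{\tau\in J:\ u_r(\tau+2^{1-r}\eps)\neq u_r(\tau)\}\]
has measure tending to zero as $r\to\infty$. Let $\mathcal R$ be the union of the intervals $(d-\eps,d-\eps/2)$ over all $\eps/2$-return times $d$. The measure of $\{\tau\in J:2^r\tau\in\mathcal R\}$ stays bounded away from zero. Hence, for large $r$, there is $t\in\mathcal R$ with
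\[u(t+2\eps)=u(t),\qquad t+2\eps\in2^rJ.\]
The interval $(t,t+2\eps)$ contains exactly one multiple of each $T_\gamma$, so
\[\nu^0(t+2\eps)-\nu^0(t)=2m.\]
Moreover, $t$ and all points of $[t+2\eps,t+4\eps]$ are $0$-regular. Apply Proposition \ref{prop: torsion} to the pair $t+2\eps$, $-t$. By \eqref{eq: dual} we have $c=2n-2m$, and therefore $m\le n$.

Suppose that $m=n$. Then $c=0$, so $e^0(t+2\eps)=0$. By \eqref{eq: u}, $e^0$ also vanishes at the regular point $2^{-r}(t+2\eps)\in J$. Since $J$ is arbitrary and $e^0$ is locally constant, $e^0$ vanishes at all regular points of $(0,\infty)$. Now \eqref{eq: u} gives $u(t)=u(t/2)=\dots=n$, by \eqref{eq: initial}. By \eqref{eq: lacunary}, every $0$-orbit increases $\nu^0$ by $2$. As $u$ is constant, the symmetric orbits account for all of these jumps, so there are no other orbits. The indices are $n+1,n+3,\dots$, again by \eqref{eq: initial} and \eqref{eq: lacunary}.
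\end{proof}

\subsection{Counting the orbits}

Assume now that $i\Sigma=\Sigma$. For $\kappa\in\{1,3\}$, let $n_\kappa$ be the number of $i$-invariant simple orbits with $\kappa_\gamma=\kappa$.

\begin{prop}\label{prop: count}
We have $n_1-n_3=n$.
\end{prop}

\begin{proof}
By \eqref{eq: smith1} and Proposition \ref{prop: half}, $e^{1/4}$ vanishes at all regular $t\ge0$. Let $t_1\le t_2\le\dots$ be the periods of the $\frac14$-orbits. The list is infinite, because $\nu^{1/4}(t)\to\infty$. By \eqref{eq: initial} and \eqref{eq: lacunary}, the $k$-th orbit has index
\[\mu_k=-n+2k-1.\]
In the following sums, $\gamma$ runs over the $i$-invariant simple orbits. Put
\[a=\sum_\gamma\frac1{T_\gamma},\qquad b=\sum_\gamma\Big(\frac12-\frac{\kappa_\gamma}4\Big)=\frac{n_1-n_3}4.\]
The number of $\frac14$-orbits of period at most $t$ is
\[\mathcal N(t)=\sum_\gamma\Big\lfloor\frac t{T_\gamma}+1-\frac{\kappa_\gamma}4\Big\rfloor.\]
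Thus $\mathcal N(t)-at$ is a finite sum of bounded periodic functions, with total mean $b$, and $\int_0^t\mathcal N=at^2/2+bt+O(1)$.

We evaluate $S(t)=\sum_{t_k\le t}(\mu_k-2at_k)$ in two ways. First, $\sum_{t_k\le t}t_k=t\mathcal N(t)-\int_0^t\mathcal N$ and $\sum_{t_k\le t}\mu_k=\mathcal N(t)^2-n\mathcal N(t)$. Hence
\[S(t)=\big(\mathcal N(t)-at\big)^2-n\mathcal N(t)+2abt+O(1)=(2b-n)\,at+O(1).\]
Second, $\mu_k-2at_k$ is bounded, so \ref{index} gives $\Delta_\gamma/T_\gamma=2a$ for each $i$-invariant $\gamma$. Since $T_\gamma\alpha_{\gamma,j}$ is irrational, each term $1-2\{t\alpha_{\gamma,j}\}$ has mean zero as $t$ runs over $T_\gamma(\kappa_\gamma/4+\Z_{\ge0})$. Hence
\[S(t)=c_{1/4}\,\mathcal N(t)+o(t)=-\frac n2\,at+o(t).\]
As $a>0$, we conclude that $b=n/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Suppose that there are finitely many simple closed orbits. By Proposition \ref{prop: count}, at least $n$ of them are $i$-invariant, and in particular symmetric. By Theorem \ref{thm: sym} there are exactly $n$ simple closed orbits in all, and the indices are as stated.
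\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: lens}]
The contact form lifts to that of a $\Gamma$-invariant star-shaped hypersurface $\Sigma$, whose Reeb flow is non-degenerate. If the quotient has finitely many simple closed orbits, so does $\Sigma$. By Theorem \ref{thm: main} there are then $n$ of them on $\Sigma$, with distinct indices. The group $\Gamma$ permutes them and preserves the indices, so it preserves each orbit. Hence the quotient has exactly $n$ simple closed orbits. Finally, $\Gamma$ acts freely on each of these circles and commutes with the flow, so it is cyclic.
\end{proof}

\end{document}
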